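\documentclass[12pt]{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\FF}{\mathbf F}
\newcommand{\PP}{\mathbf P}
\newcommand{\Aff}{\mathbf A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Torsion orders and composition of forms]{Torsion orders of Fano complete intersections and composition of forms}
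\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $X$ be a smooth complete intersection of dimension $n\geq 1$ and multidegree $(d_1,\dots,d_r)$ in $\PP^{n+r}$, over an arbitrary field. We assume that $X$ is Fano, that is, $\sum d_i\leq n+r$. Some positive multiple $e\Delta_X$ of the diagonal is then rationally equivalent to the sum of a cycle $X\times z$, with $z$ a zero-cycle, and of a cycle that does not dominate the first factor. The least such $e$ is the torsion order $\Tor(X)$. It equals $1$ if $X$ is stably rational, and it divides the degree of every unirational parametrization of $X$. By a method of Roitman \cite{Roi}, Chatzistamatiou and Levine \cite{CL} proved that $\Tor(X)$ divides $\prod d_i!$. The problem we consider is to decide how far this bound is from the truth.

Our first result, Theorem \ref{MT}, is that the bound is attained. If $X$ is the generic complete intersection, viewed over the field generated by its coefficients, then in every characteristic
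\[
\Tor(X)=d_1!\cdots d_r!.
\]
It was shown in \cite{CL} that this torsion order is divisible by $\prod_i \lcm(1,\dots,d_i)$, which gives the exact value when all $d_i\leq 3$.

Our second result concerns the very general Fano hypersurface $X$ of degree $d$ and dimension $n$ over an algebraically closed field, for instance over $\mathbf C$. By Theorem \ref{VG}, $\Tor(X)$ is divisible by the \emph{product} of any integers $m_1,\dots,m_s\geq 2$ such that
\[
\sum_i \bigl(m_i+2\lceil\log_2(n+1)\rceil\bigr)<d,
\qquad\text{or}\qquad
\sum_i(2m_i+5)<d \ \text{ and }\ n\geq 12s^2 .
\]
It follows that $\Tor(X)=(d!)^{1-o(1)}$ when $d\to\infty$ and $\log n=d^{o(1)}$, and that $\Tor(X)\geq (d!)^{1/2-o(1)}$ uniformly in $n$.

Earlier lower bounds in the very general case rest on the specialization method of Voisin \cite{V} and of Colliot-Th\'el\`ene and Pirutka \cite{CTP}. After work of Totaro \cite{T} and of Chatzistamatiou and Levine \cite{CL} in large degree, Schreieder \cite{S} showed for $d\geq4$ that $\Tor(X)$ is divisible by every $m\leq d-\log_2n$ invertible in the ground field. This was refined by Lange and Schreieder \cite{LS} and extended to complete intersections by Lange and Zhang \cite{LZ}. Recently Hotchkiss \cite{H}, for $d\geq5$, and B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ}, for $d=4$, proved that $\Tor(X)>1$ in every dimension, in characteristic different from $2$. To our knowledge, all lower bounds known for Fano hypersurfaces, generic or very general, divide $\lcm(1,\dots,d)=e^{d+o(d)}$.

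Both of our proofs degenerate $X$ to a composition $P(Y_0,Y_1,\dots)=0$, and in both each inner polynomial $Y_i$ contributes its own factor to the torsion order. In the generic case the $Y_i$ have prime degree $p$, and the resulting recursion is Legendre's formula $v_p((pe)!)=e+v_p(e!)$. We also use the specialization method throughout, and we take from \cite{CL} the degeneration that splits off a hyperplane. The diagonal forms of Section \ref{secVG} are modelled on the Fermat--Pfister forms of \cite{S}. The use of non-linear terms to make the degree independent of the dimension has precedents, for $m=2$, in \cite{H} and \cite{BBPZ}.

\section{Preliminaries}

\subsection{Zero-cycles}\label{zero}
Schemes are of finite type over a field, and scalars are extended tacitly when we form products. Recall that $\CH_0$ is unchanged by a purely transcendental extension of the ground field. For $T$ proper and non-empty, $\ind(T)$ is the positive generator of $\deg\CH_0(T)$. For $X\subset\PP^N$ of pure dimension $n$ we set
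\[
h_X=c_1(\cO(1))^n\cap[X]\in\CH_0(X).
\]
Complete intersections are allowed to be singular or non-reduced.

If $S$ is the union of two closed subschemes $S_1$ and $S_2$, the sequence
\begin{equation}\label{MV}
\CH_0(S_1\cap S_2)\longrightarrow\CH_0(S_1)\oplus\CH_0(S_2)\longrightarrow\CH_0(S)\longrightarrow0
\end{equation}
is exact \cite[Example 1.8.1]{F}. For a scheme over a discrete valuation ring there is a specialization map from $\CH_0$ of the generic fibre to $\CH_0$ of the special fibre \cite[\S20.3]{F}. It sends a cycle to the special fibre of its closure, and it is compatible with Chern classes and with exterior products.

\subsection{Torsion orders}\label{tor}
Let $X$ be smooth, projective and geometrically integral over a field $F$, and let $\delta\in X(F(X))$ be its generic point. We use the following facts from \cite[\S1]{CL}. The torsion order is the order of $\delta$ in the cokernel of $\CH_0(X)\to\CH_0(X_{F(X)})$. If $e=\Tor(X)$, there is $z\in\CH_0(X)$ such that
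\begin{equation}\label{act}
e\,x=z\quad\text{in }\CH_0(X_E)
\end{equation}
for every extension $E/F$ and every $x\in X(E)$. If $F$ is algebraically closed, the torsion order is unchanged by extension of $F$.

We call a hypersurface over an algebraically closed field \emph{very general} if its coefficients are algebraically independent over the prime field. Its torsion order depends only on its degree, its dimension and the characteristic.

\subsection{Generic complete intersections}\label{gen}
Let $k$ be a field and let $o=(1:0:\dots:0)\in\PP^N$. For $1\leq i\leq c$, with $c\leq N$, let $V_i$ be either the space of all forms of some degree $d_i\geq1$ over $k$, or the subspace of those vanishing at $o$. Put $V=\prod V_i$. The generic point of $V$ defines a complete intersection $B\subset\PP^N$ over $k(V)$. We call it the \emph{generic} complete intersection over $k$ if no vanishing is imposed, and the \emph{pointed generic} one if all the forms vanish at $o$. In the mixed cases $o\notin B$.

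\begin{lem}\label{generators}
Let $Z$ be a proper $k$-scheme. The group $\CH_0(Z\times B)$ is generated by the classes $\alpha\times h_B$, together with the classes $\alpha\times o$ if $o\in B$, where $\alpha$ runs over $\CH_0(Z)$. In particular, if $o\notin B$ and $Z\neq\emptyset$, then $\ind(Z\times B)=\ind(Z)\prod d_i$.
\end{lem}

\begin{proof}
The incidence scheme $\cB\subset V\times(\PP^N\setminus o)$ is a vector bundle of rank $\dim V-c$ over $\PP^N\setminus o$. Hence $\CH_{\dim V}(Z\times\cB)$ is generated by the pull-backs of the classes $\alpha_j\times\Lambda_{c-j}$, where $\alpha_j\in\CH_j(Z)$ and $\Lambda_{c-j}$ is a linear space of dimension $c-j$. This group surjects onto $\CH_0(Z\times(B\setminus o))$ by restriction to the generic fibre over $V$. The part of $\cB$ lying over $\Lambda_{c-j}$ has dimension at most $\dim V-j$, so the generators with $j>0$ restrict to zero. Those with $j=0$ restrict to $\alpha_0\times h_B$. The localization sequence concludes the proof.
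\end{proof}

\begin{lem}\label{spec}
Let $X\subset\PP^N$ be a pointed generic complete intersection over $k$, let $T$ be a proper $k$-scheme, and let $\tau,\tau'\in\CH_0(T)$ satisfy $\tau\times o=\tau'\times h_X$ in $\CH_0(T\times X)$. Then $\tau\times o=\tau'\times h_{X'}$ for every complete intersection $X'\subset\PP^N$ of the same multidegree which contains $o$ and is defined over an extension $k'$ of $k$.
\end{lem}

\begin{proof}
Let $f_i$ be the equations of $X'$, and let $g_i$ be generic forms over $k'$ of the same degrees vanishing at $o$. The equations $f_i+\lambda g_i$ define a flat family over $k'(g)[\lambda]_{(\lambda)}$ with section $o$. Its generic fibre is obtained from $X$ by extension of scalars. We specialize the relation and note that $k'(g)/k'$ is purely transcendental.
\end{proof}

\begin{lem}\label{CY}
Let $W_0\subset\PP^{\kappa-1}$ be a pointed generic complete intersection over $k$ of multidegree $(e_1,\dots,e_r)$, with $\sum e_i=\kappa>r$. Then $o$ and $h_{W_0}$ are $\ZZ$-linearly independent in $\CH_0(W_0)$.
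\end{lem}

\begin{proof}
If $\kappa=r+1$, then $W_0$ consists of two distinct rational points and the assertion is clear. Assume $\dim W_0\geq1$ and suppose that $a\,o=b\,h_{W_0}$ with $(a,b)\neq(0,0)$. Taking degrees gives $a\neq0$.

Let $W'$ be a smooth complete intersection of the same multidegree over an algebraically closed extension of $k$. Lemma \ref{spec} and a change of coordinates give $a\,x=b\,h_{W'}$ for every closed point $x$. The degree zero part of $\CH_0(W')$ is therefore killed by $a$. It is also divisible, so $\CH_0(W')=\ZZ$. In characteristic zero this implies that $W'$ has no non-zero regular form of top degree \cite{BS}, which is absurd since its canonical bundle is trivial.

In characteristic $\ell>0$, Esnault's theorem \cite{E} now gives $\#W'(\FF_q)\equiv1\pmod q$ for every smooth $W'$ of this multidegree over a finite field $\FF_q$ of characteristic $\ell$. Let $f_1,\dots,f_r$ be the equations of $W'$, and let $H$ be the coefficient of $(y_0\cdots y_{\kappa-1})^{\ell-1}$ in $(f_1\cdots f_r)^{\ell-1}$. Summing $\prod_i(1-f_i^{q-1})$ over $\FF_q^\kappa$, as in the theorem of Chevalley and Warning, yields
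\[
\#W'(\FF_q)-1\equiv\pm N_{\FF_q/\FF_\ell}(H)\pmod\ell .
\]
But $H$ is a non-zero polynomial in the coefficients of the $f_i$, as one sees by taking monomials with product $y_0\cdots y_{\kappa-1}$. So $H\neq0$ for some smooth $W'$ over some finite field, a contradiction.
\end{proof}

\subsection{Valuations and symbols}\label{val}
Let $k_0$ be the algebraic closure of a prime field and let $K=k_0((\varepsilon^{\QQ}))$ be the field of Hahn series. It is algebraically closed and uncountable, and carries a valuation $w$ with $w(\varepsilon)=1$. Given real numbers $\gamma_1,\dots,\gamma_q$ such that $1,\gamma_1,\dots,\gamma_q$ are linearly independent over $\QQ$, we set
\[
\Gamma=\QQ\oplus\ZZ\gamma_1\oplus\dots\oplus\ZZ\gamma_q,\qquad L=k_0((\varepsilon^\Gamma)).
\]
The field $L$ is complete, so $w$ extends uniquely to an algebraic closure $\bar L$, with values in $\Gamma\otimes\QQ$.

For $a_1,\dots,a_q\in\bar L^\times$, let $D(a_1,\dots,a_q)$ be the determinant of the matrix whose $(i,j)$ entry is the coefficient of $\gamma_j$ in $w(a_i)$. If $a_i+a_j=1$ with $i\neq j$, then $w(a_i)$ and $w(a_j)$ are equal or one of them is zero. Hence $D$ defines a homomorphism $K_q^M(\bar L)\to\QQ$ on Milnor $K$-theory. It is invariant under $L$-automorphisms and takes integer values on $K_q^M(L)$. For $L'/L$ finite and $\xi\in K^M_q(L')$, the base change formula for norms \cite[\S1]{Rost} thus gives
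\begin{equation}\label{norm}
[L':L]\,D(\xi)=D(N_{L'/L}\,\xi)\in\ZZ .
\end{equation}
We shall also need Weil reciprocity \cite[Proposition 2.2]{Rost}: if $C$ is a normal proper curve over $L$ and $\xi\in K^M_{q+1}(L(C))$, then
\begin{equation}\label{weil}
\sum_{P\in C}N_{L(P)/L}\,\partial_P\xi=0 .
\end{equation}
Here $P$ runs over the closed points, and the residue is normalized by $\partial_P\{g,a_1,\dots,a_q\}=\ord_P(g)\{a_1(P),\dots,a_q(P)\}$ when the $a_j$ are units at $P$.

\section{The generic complete intersection}

\begin{theorem}\label{MT}
Let $k$ be a field and let $X\subset\PP^N$ be the generic complete intersection over $k$ of multidegree $(d_1,\dots,d_r)$, where $r<N$ and $\sum d_i\leq N$. Then
\[
\Tor(X)=d_1!\cdots d_r!.
\]
\end{theorem}

\begin{proof}
Put $e=\Tor(X)$. By \cite[Proposition 4.1]{CL}, $e$ divides $\prod d_i!$. By Lemma \ref{generators} we have $\CH_0(X)=\ZZ h_X$, so $e\,\delta=b\,h_X$ over the function field of $X$, for some integer $b$. Write $\delta=(1:\xi_1:\dots:\xi_N)$. The translation taking $\delta$ to $o$ identifies $X$, extended to its function field, with the pointed generic complete intersection over $k(\xi)$. Theorem \ref{next} below, applied with $T=\Spec k(\xi)$, shows that $\prod d_i!$ divides $e$.
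\end{proof}

The auxiliary scheme $T$ in the next statement is what allows an induction.

\begin{theorem}\label{next}
Let $X\subset\PP^N$ be the pointed generic complete intersection over a field $k$ of multidegree $(d_1,\dots,d_r)$, with $\sum d_i\leq N$. Let $T$ be a non-empty proper $k$-scheme, and let $\tau,\tau'\in\CH_0(T)$ satisfy
\begin{equation}\label{rel}
\tau\times o=\tau'\times h_X\quad\text{in }\CH_0(T\times X).
\end{equation}
Then $\deg\tau$ is divisible by $\ind(T)\prod d_i!$.
\end{theorem}

\begin{proof}
We fix a prime $p$ and prove that
\begin{equation}\label{goal}
v_p(\deg\tau)\geq v_p(\ind T)+\sum_iv_p(d_i!)
\end{equation}
by induction on $\sum d_i$, for all $k$, $T$ and $N$ at once. The case $r=0$ is trivial. If some $d_i$ equals $1$, we use Lemma \ref{spec} to specialize the corresponding equation to $x_N=0$ and the others to pointed generic forms in $x_0,\dots,x_{N-1}$, and the induction hypothesis applies. So we assume that all $d_i\geq2$.

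\medskip
\emph{First case: some degree, say $d_1$, is prime to $p$.} Let $X'=\{f_1=\dots=f_r=0\}$ be pointed generic of multidegree $(d_1-1,d_2,\dots,d_r)$, and let $l$ be a generic linear form. By Lemma \ref{spec}, the relation \eqref{rel} holds on
\[
\{lf_1=f_2=\dots=f_r=0\}=X'\cup H,\qquad H=\{l=f_2=\dots=f_r=0\},
\]
whose class $h$ is $h_{X'}+h_H$. By \eqref{MV}, the element $\tau\times o-\tau'\times h_{X'}$ of $\CH_0(T\times X')$ comes from $T\times(X'\cap H)$. Now $X'\cap H$ is one of the schemes of \ref{gen}, and it does not contain $o$. By Lemma \ref{generators}, the image of $\CH_0(T\times(X'\cap H))$ in $\CH_0(T\times X')$ is $\CH_0(T)\times h_{X'}$. Thus $\tau\times o=\tau''\times h_{X'}$ for some $\tau''$. Since $v_p(d_1!)=v_p((d_1-1)!)$, the induction hypothesis gives \eqref{goal}.

\medskip
\emph{Second case: $d_i=pe_i$ for all $i$.} If all $e_i$ equal $1$, taking degrees in \eqref{rel} gives $\deg\tau=p^r\deg\tau'$, hence \eqref{goal}. We may therefore assume that $\kappa=\sum e_i$ satisfies $r<\kappa\leq N$.

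Let $Y_0,\dots,Y_N$ be forms of degree $p$ on $\PP^N$, generic subject to $Y_1(o)=\dots=Y_N(o)=0$, and let $k'$ be the field generated over $k$ by their coefficients. They have no common zero. In a second copy of $\PP^N$, with coordinates $y_0,\dots,y_N$, let $W$ be the pointed generic complete intersection over $k'$ of multidegree $(e_1,\dots,e_r)$, and let $F$ be its field of definition. We set
\[
B=\{Y_0=\dots=Y_{\kappa-1}=0\},\qquad W_0=W\cap\{y_\kappa=\dots=y_N=0\}.
\]
Up to a purely transcendental extension, $W_0\subset\PP^{\kappa-1}$ is pointed generic over $k'$, and it is of the type considered in Lemma \ref{CY}. The class $h_{W_0}$ maps to $h_W$ in $\CH_0(W)$. The scheme $B$ is defined over $k'$ and avoids $o$, so Lemma \ref{generators} gives
\begin{equation}\label{index}
\ind(T\times B)=p^\kappa\ind(T).
\end{equation}

Over $F(\lambda)$ we consider the finite morphism
\[
\Phi=(Y_0:\dots:Y_{\kappa-1}:\lambda Y_\kappa:\dots:\lambda Y_N):\PP^N\longrightarrow\PP^N .
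\]
It fixes $o$. Hence $X_\lambda=\Phi^{-1}(W)$ is a complete intersection of multidegree $(d_1,\dots,d_r)$ containing $o$, and \eqref{rel} holds on $X_\lambda$ by Lemma \ref{spec}. We embed $X_\lambda$ in $\PP^N\times W$ as the graph of $\Phi$, and take its closure over $R=F[\lambda]_{(\lambda)}$. On this closure we have $y_jY_i(x)=\lambda y_iY_j(x)$ for $i<\kappa\leq j$. Its special fibre is therefore supported in
\[
S=(\PP^N\times W_0)\cup(B\times W).
\]
The two members of this union meet along $B\times W_0$. The point $o$ specializes to $(o,o)\in\PP^N\times W_0$.

\begin{lem}\label{eta}
The class $h_{X_\lambda}$ specializes to the class of a zero-cycle $\eta$ on $\PP^N\times W_0$ whose image in $\CH_0(W_0)$ is $p^rh_{W_0}$.
\end{lem}

\begin{proof}
Let $\Lambda\subset\PP^N$ be a linear space of dimension $r$ defined over $k$. Since $r<\kappa$, it does not meet $B$. So $\Phi|_\Lambda$ extends over $R$, and its special fibre is the finite morphism $\psi=(Y_0:\dots:Y_{\kappa-1}):\Lambda\to\PP^{\kappa-1}$. The equations of $W_0$ are generic over $k'$ in linear systems whose only base point is $o$, so $\psi^{-1}(W_0)$ is finite. The inverse image of $W$ in $\Lambda_R$, being cut out by $r$ equations, is thus finite and flat over $R$. Its generic fibre $\Lambda\cap X_\lambda$ represents $h_{X_\lambda}$.

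We take for $\eta$ the cycle of $\psi^{-1}(W_0)$, embedded by the graph of $\psi$. The cycle $\psi_*[\Lambda]$ is rationally equivalent to $p^r$ times an $r$-plane. Intersecting with the $r$ divisors that define $W_0$ and using the projection formula, we get $\psi_*[\psi^{-1}(W_0)]=p^rh_{W_0}$.
\end{proof}

We now specialize \eqref{rel}. The class
\[
\tau\times(o,o)-\tau'\times\eta\ \in\ \CH_0(T\times\PP^N\times W_0)
\]
vanishes in $\CH_0(T\times S)$. By \eqref{MV}, it is the image of a class $\zeta\in\CH_0(T\times B\times W_0)$ which vanishes in $\CH_0(T\times B\times W)$. By Lemma \ref{generators}, applied over $k'$ with $Z=T\times B$, we may write
\[
\zeta=\theta\times o-\theta'\times h_{W_0},\qquad\theta,\theta'\in\CH_0(T\times B).
\]
The vanishing of $\zeta$ on $T\times B\times W$ says that $\theta\times o=\theta'\times h_W$. The induction hypothesis, for the field $k'$, the scheme $T\times B$ and the multidegree $(e_1,\dots,e_r)$, gives with \eqref{index}
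\[
v_p(\deg\theta)\geq v_p(\ind T)+\kappa+\sum_iv_p(e_i!)=v_p(\ind T)+\sum_iv_p(d_i!).
\]
Finally we push forward to $W_0$. By Lemma \ref{eta},
\[
(\deg\tau)\,o-p^r(\deg\tau')\,h_{W_0}=(\deg\theta)\,o-(\deg\theta')\,h_{W_0}.
\]
Lemma \ref{CY} shows that $\deg\tau=\deg\theta$, and \eqref{goal} follows.
\end{proof}

\begin{example}
The generic Fano quartic and quintic have torsion orders $24$ and $120$, where \cite{CL} gives the divisors $12$ and $60$. In general, by Lemma \ref{generators} and Theorem \ref{MT}, the degree zero part of $\CH_0$ of the pointed generic Fano complete intersection is cyclic of order $\prod(d_i-1)!$, generated by $(\prod d_i)\,o-h_X$.
\end{example}

\section{The very general hypersurface}\label{secVG}

Over an algebraically closed field the index in \eqref{index} is equal to $1$. We recover its effect by making the coefficients of the forms $Y_i$ into coordinates, and we measure it with the determinant $D$ of \ref{val}.

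\begin{theorem}\label{VG}
Let $X\subset\PP^{n+1}$ be a very general hypersurface of degree $d\leq n+1$ over an algebraically closed field of any characteristic. Let $m_1,\dots,m_s\geq2$ be integers satisfying one of the following conditions:
\begin{enumerate}
\item[(i)] $\sum_i\bigl(m_i+2\lceil\log_2(n+1)\rceil\bigr)<d$;
\item[(ii)] $\sum_i(2m_i+5)<d$ and $n\geq12s^2$.
\end{enumerate}
Then $m_1\cdots m_s$ divides $\Tor(X)$.
\end{theorem}

The proof uses a criterion which makes no assumption on the singularities of the degenerate hypersurface. We keep the notation of \ref{val}. Let $U$ be an affine $K$-scheme and let $(E,w)$ be a valued extension of $K$, with value group $\Gamma_E\supset\QQ$ of arbitrary rank. We say that $x\in U(E)$ is \emph{bounded} if for each $g\in\cO(U)$ there is a rational number $C$ with $w(g(x))\geq C$.

\begin{prop}\label{crit}
Let $X_0\subset\PP^{n+1}_K$ be a hypersurface of degree $d\leq n+1$, let $U\subset X_0$ be an affine open subset, let $f_1,\dots,f_q$ be units on $U$, and let $M$ be a positive integer. Assume the following.
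\begin{enumerate}
\item For every valued extension $E$ of $K$ and every unbounded $x\in U(E)$, the element $w(f_1(x))\wedge\dots\wedge w(f_q(x))$ is divisible by $M$ in $\bigwedge^q\Gamma_E$.
\item For some choice of $\gamma_1,\dots,\gamma_q$, there is a smooth point $x\in U(L)$ with $D(f_1(x),\dots,f_q(x))=\pm1$.
\end{enumerate}
Then $M$ divides the torsion order of the very general hypersurface of degree $d$ and dimension $n$ in the characteristic of $K$.
\end{prop}

\begin{proof}
For a closed point $P$ of $X_{0,L}$ we set
\[
\varphi(P)=[L(P):L]\,D(f_1(P),\dots,f_q(P))
\]
if $P\in U_L$, and $\varphi(P)=0$ otherwise. This is an integer by \eqref{norm}. We claim that $\varphi$ induces a homomorphism $\CH_0(X_{0,L})\to\ZZ/M$.

Let $C$ be the normalization of an integral curve in $X_{0,L}$, and let $g\in L(C)^\times$. We must show that $\varphi$ is divisible by $M$ on the image of $\mathrm{div}(g)$. This is clear if the curve misses $U_L$. Otherwise we apply $D$ to \eqref{weil} with $\xi=\{g,f_1,\dots,f_q\}$. By \eqref{norm}, the points of $C$ lying over $U_L$ contribute exactly the value of $\varphi$ on the image of $\mathrm{div}(g)$.

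Let $P$ be any other closed point of $C$. Let $w_P$ be the valuation on $L(C)$ composed of $\ord_P$ and of the valuation $w$ of $L(P)$, and let $\Gamma_P$ be its value group. As $U$ is affine and $X_0$ is separated, some element of $\cO(U)$ has a pole at $P$. So the generic point of $C$ is an unbounded point of $U$ for $w_P$. Consider the multilinear integer-valued function
\[
(a_1,\dots,a_q)\longmapsto D\bigl(N_{L(P)/L}\,\partial_P\{g,a_1,\dots,a_q\}\bigr)
\]
on $(L(C)^\times)^q$. It vanishes if some $w_P(a_j)$ is zero, for then $a_j$ is a unit at $P$ with $w(a_j(P))=0$. It is alternating because $\{a,a\}=\{a,-1\}$. Hence it factors through $\bigwedge^q\Gamma_P$, and by (1) the contribution of $P$ is divisible by $M$. This proves the claim. Note that $\varphi$ vanishes on cycles defined over $K$, since $w(K^\times)=\QQ$.

Let $F_0$ be the equation of $X_0$. Choose a form $G$ of degree $d$ over $K$ whose coefficients are algebraically independent over the field generated by those of $F_0$. The family $F_0+\lambda G=0$ is flat over $K[[\lambda]]$, and its geometric generic fibre $X$ is very general. Put $e=\Tor(X)$. The decomposition of $e\Delta_X$ is defined over a finite extension of $K((\lambda))$, which has the form $K((\lambda'))$. By Hensel's lemma, the point $x$ of (2) lifts to an $L[[\lambda']]$-point $\tilde x$ of the family. By \eqref{act}, $e\,\tilde x$ is rationally equivalent over $L((\lambda'))$ to a cycle defined over $K((\lambda'))$. Specializing, we find that $e\,x$ is rationally equivalent on $X_{0,L}$ to a cycle defined over $K$. Since $\varphi(x)=\pm1$, we conclude that $M$ divides $e$.
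\end{proof}

\begin{proof}[Proof of Theorem \ref{VG}]
In case (i) we put $a=\lceil\log_2(n+1)\rceil$ and $b=0$. In case (ii) we put $a=3$ and $b=\lfloor n/2s\rfloor-2$. In both cases $1+s(1+a+2b)\leq n+1$. So among the coordinates of $\Aff^{n+1}$ we may single out a coordinate $t$ and $s$ disjoint blocks
\[
z_i,\qquad\sigma_{i1},\dots,\sigma_{ia},\qquad u_{i1},v_{i1},\dots,u_{ib},v_{ib}\qquad(1\leq i\leq s).
\]
We call the $\sigma_{il}$ and the $u_{ij}$ the \emph{parameters} of the $i$-th block, and we set $\pi_i=\sigma_{i1}\cdots\sigma_{ia}$. Let $\cG_i$ be the set consisting of the $n$ coordinates other than $z_i$ and of the $sb$ polynomials $u_{i'j}v_{i'j}-1$, taken from all the blocks.

To each $g\in\cG_i$ we attach a squarefree monomial $\mu_i(g)$ in the parameters of the $i$-th block. We require that these monomials be distinct from each other and from $\pi_i$, and that
\begin{enumerate}
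\item[(a)] $\mu_i(\sigma_{il})=\pi_i/\sigma_{i,l+1}$, with $l$ read modulo $a$;
\item[(b)] $\mu_i(v_{ij})$ and $\mu_i(u_{ij}v_{ij}-1)$ involve no $u_{ij'}$ with $j'\geq j$.
\end{enumerate}
In case (i) this is possible because $\pi_i$ has $2^a-1\geq n$ proper divisors. In case (ii) we use only monomials of degree at most $2$. For (b) we take $\sigma_{i1},\sigma_{i2}$ when $j=1$, and $\sigma_{i1}u_{i,j-1},\sigma_{i2}u_{i,j-1}$ when $j>1$. There are $1+(b+3)(b+4)/2$ monomials available. This is enough, since $b+4\geq6s$ and $n+sb<3s(b+3)$.

Put $A=2^b(a+1)$. Set $c_g=\varepsilon$ if $g$ is a coordinate, and $c_g=\varepsilon^{-A}$ otherwise. We define
\begin{equation}\label{Y}
Y_i=-\pi_iz_i+\pi_iz_i^{m_i}+\sum_{g\in\cG_i}c_g\,\mu_i(g)\,g^{m_i}
\end{equation}
and consider the equation
\begin{equation}\label{X0}
t\prod_{i=1}^s\pi_iY_i=\varepsilon^s .
\end{equation}
The degree of $\pi_iY_i$ is at most $m_i+2a$ in case (i), and at most $2m_i+5$ in case (ii). So \eqref{X0} has degree at most $d$. Homogenizing it in degree $d$ gives a hypersurface $X_0\subset\PP^{n+1}_K$.

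Let $U$ be the open subset of $X_0\cap\Aff^{n+1}$ where no $u_{ij}$ vanishes. By \eqref{X0}, all the parameters and all the $Y_i$ are units on $U$. We take these $q=s(a+b+1)$ functions as $f_1,\dots,f_q$, and we check the hypotheses of Proposition \ref{crit} for $M=m_1\cdots m_s$.

\begin{lem}\label{dominant}
Let $x\in U(E)$ be unbounded. Then, for every $i$, some term of \eqref{Y} has strictly smaller valuation at $x$ than the first term $-\pi_iz_i$.
\end{lem}

\begin{proof}
Suppose that this fails for some $i$, which we drop from the notation. All functions are evaluated at $x$. The term of \eqref{Y} with $g=\sigma_1$ is non-zero, so $z\neq0$. From $w(z^m)\geq w(z)$ we get $w(z)\geq0$, and hence
\begin{equation}\label{ineq}
w(c_g)+w(\mu(g))+m\,w(g)\geq w(\pi)\qquad(g\in\cG).
\end{equation}
By (a), this gives $m\,w(\sigma_l)\geq w(\sigma_{l+1})-1$. Choosing $l$ with $w(\sigma_l)$ minimal, we see that $w(\sigma_l)\geq-1$ for all $l$. Let $\mu''(g)$ be the product of the $u_j$ that occur in $\mu(g)$. Then \eqref{ineq} implies
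\begin{equation}\label{ineq2}
m\,w(g)\geq-w(c_g)-a-w(\mu''(g)).
\end{equation}

Put $C_j=2^{j-1}(a+1)$, so that $C_j=1+a+\sum_{j'<j}C_{j'}$ and $A=C_{b+1}$. We show by induction on $j$ that $w(u_j)\leq C_j$. By (b), \eqref{ineq2} and the induction hypothesis, we have $m\,w(v_j)\geq-C_j$ and $m\,w(u_jv_j-1)\geq A+1-C_j>0$. Therefore $w(u_j)=-w(v_j)\leq C_j$.

We may now apply \eqref{ineq2} to every $g\in\cG$. It shows that every coordinate has valuation at least $-A$, and that $w(u_{i'j}v_{i'j}-1)>0$ for all $i'$ and $j$. In particular $w(u_{i'j}^{-1})=w(v_{i'j})\geq-A$. The coordinates and the $u_{i'j}^{-1}$ generate $\cO(U)$, so $x$ is bounded, a contradiction.
\end{proof}

Let $x\in U(E)$ be unbounded, and fix $i$. Each non-zero term of \eqref{Y} other than the first has valuation in $w(\mu)+m_i\Gamma_E$, where $\mu$ is $\pi_i$ or $\mu_i(g)$. Here we use that $\QQ$ is divisible. By Lemma \ref{dominant}, the least valuation of a term is attained only among these terms.

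If it is attained once, then $w(Y_i/\mu)\in m_i\Gamma_E$ for the corresponding $\mu$. If it is attained at least twice, then $w(\mu/\mu')\in m_i\Gamma_E$ for two distinct squarefree monomials $\mu,\mu'$. In both cases we have found a Laurent monomial in $Y_i$ and the parameters of the $i$-th block which has an exponent equal to $\pm1$ and whose valuation lies in $m_i\Gamma_E$. For different $i$ these monomials involve disjoint subsets of $\{f_1,\dots,f_q\}$. After a unimodular monomial change of the $f_j$, which alters their exterior product only by a sign, all $s$ of them are among the $f_j$. This proves hypothesis (1).

For hypothesis (2), take $\gamma_1,\dots,\gamma_q$ close to $0$ and index them by the functions $f_j$. We give each parameter the value $\varepsilon^\gamma$, with its own $\gamma$, and we set $\eta_i=\varepsilon^{1+\gamma}$, with the $\gamma$ attached to $Y_i$. We put
\[
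v_{ij}=u_{ij}^{-1},\qquad t=\varepsilon^s\Big/\prod_i\pi_i\eta_i,
\]
and we give the value $0$ to all remaining coordinates except the $z_i$. The terms of \eqref{Y} with coefficient $\varepsilon^{-A}$ vanish. After division by $\pi_i$, the equations $Y_i=\eta_i$ become
\[
z_i^{m_i}-z_i+R_i(z_1,\dots,z_s)=0\qquad(1\leq i\leq s),
\]
where the non-zero coefficients of the polynomials $R_i$ have valuation close to $1$, hence positive. By Hensel's lemma this system has a solution in $L$ reducing to $0$, at which $\det(\partial Y_i/\partial z_{i'})\neq0$.

We obtain a point $x\in U(L)$ with $D(f_1(x),\dots,f_q(x))=\pm1$. The $Y_i$ and the coordinates other than the $z_i$ form \'etale coordinates on $\Aff^{n+1}$ at $x$. In these coordinates the equation \eqref{X0} has non-zero derivative with respect to $t$, so $x$ is a smooth point of $X_0$. The theorem now follows from Proposition \ref{crit}.
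\end{proof}

\begin{cor}\label{growth}
There is an absolute constant $C$ such that every very general hypersurface $X\subset\PP^{n+1}$ of degree $3\leq d\leq n+1$ satisfies
\[
\log\Tor(X)\geq d\log d-d\log\log(n+1)-Cd
\]
and
\[
\log\Tor(X)\geq\tfrac12\,d\log d-Cd .
\]
\end{cor}

\begin{proof}
Put $c=2\lceil\log_2(n+1)\rceil$. For each prime $p$, Theorem \ref{VG}(i) with all $m_i=p$ gives $v_p(\Tor X)\geq\lfloor(d-1)/(p+c)\rfloor$. By the estimates of Chebyshev and Mertens, $\sum_{p\leq d}\log p=O(d)$ and, for $c<d$,
\[
\sum_{p\leq d}\frac{\log p}{p+c}\geq\sum_{c<p\leq d}\frac{\log p}{p}-c\sum_{p>c}\frac{\log p}{p^2}=\log d-\log c-O(1).
\]
This proves the first inequality, which is trivial when $c\geq d$. It implies the second when $n<d^2$. If $n\geq d^2$, then $s=\lfloor(d-1)/(2p+5)\rfloor$ satisfies $12s^2\leq n$, and Theorem \ref{VG}(ii) gives $v_p(\Tor X)\geq s$. We conclude using $\sum_{p\leq d}\log p/(2p+5)=\frac12\log d+O(1)$.
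\end{proof}

Since $\Tor(X)$ divides $d!$ and $\log d!=d\log d+O(d)$, this gives the asymptotic statements of the introduction.

\begin{example}
Take $d=n=1000$. Condition (i) holds with $s=27$ and all $m_i=16$. So $2^{108}$ divides the degree of every unirational parametrization of the very general complex hypersurface of degree $1000$ in $\PP^{1001}$. The largest power of $2$ dividing $\lcm(1,\dots,1000)$ is $2^9$.
\end{example}

\begin{remark}
For the very general hypersurface we obtain the order of growth, not the exact value, and Theorem \ref{VG} says nothing in small degree. When $n$ is very large compared with $d$, we do not know whether the constant $\frac12$ in Corollary \ref{growth} can be replaced by $1$. In our construction it comes from the terms $(uv-1)^{m_i}$ of \eqref{Y}.
\end{remark}

\end{document}
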